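# A deterministic quasi-polynomial-time algorithm for minimum weight perfect matching with a group constraint

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of finding a minimum weight perfect matching whose edge labels, taken from a finite abelian group, add up to a prescribed element. For polynomially bounded weights, it has long been solvable in randomized polynomial time. Its deterministic complexity on general graphs has been open even for the group of order two.

Our main result is a deterministic quasi-polynomial-time algorithm for polynomially bounded weights and groups of polylogarithmic order. It also applies to minimum weight odd $T$-joins, shortest odd cycles under conservative weights, and linear matroid parity over the rationals. The algorithm rests on an optimality theorem for the degree of a linear combination of Pfaffians with low-rank coefficient matrices.

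**Keywords:** Perfect matching, Parity constraint, Degree of Pfaffian, Weighted Edmonds' problem, Derandomization

## 1 Introduction

The weighted perfect matching problem has a well-known algebraic form. For a graph $G=(V,E)$ with edge weights $w_e$, give each edge $e=uv$ a variable $x_e$. Form the skew-symmetric matrix with $(u,v)$-entry $x_et^{w_e}$ and $(v,u)$-entry $-x_et^{w_e}$. The monomials of its Pfaffian correspond to the perfect matchings, and so the degree of the Pfaffian in $t$ is the maximum weight of a perfect matching.

Suppose that each edge also has a label $\gamma_e$ in a finite abelian group $\Gamma$, and that we only accept matchings with a given label sum $g$. The accepted matchings are enumerated by a linear combination of $|\Gamma|$ Pfaffians, one for each character of $\Gamma$. Random substitution therefore solves the problem in time polynomial in the graph size, $|\Gamma|$, and the largest weight [3, 17].

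Removing the randomness is an open problem even for $\Gamma=\mathbf Z_2$. This case contains the *bounded correct parity matching problem* of El Maalouly, Steiner, and Wulf [6]. It also contains the minimum weight odd $T$-join problem and the shortest odd cycle problem in graphs without negative cycles [5, 18]. Sebő's recent survey [19] records their deterministic complexity as open, even for weights $\pm1$. Geelen and Kapadia [10] use a randomized algorithm for $\Gamma=\mathbf Z_2^k$ to compute the girth of perturbed graphic matroids. To our knowledge, no deterministic quasi-polynomial bound was known for these problems on general graphs.

Our main result is the following.

**Theorem 1.1.** *Let $N\ge4$ bound the input size, $|\Gamma|$, and the absolute values of the integer weights. In deterministic time*
$$N^{O(|\Gamma|\log^2N\,\log^4(|\Gamma|\log N))},$$
*we can find a minimum weight solution with label sum $g$, or decide that none exists, among each of the following:*

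1. *the parity bases of a matroid represented over $\mathbf Q$;*
2. *the perfect matchings of a graph;*
3. *the $T$-joins of a graph.*

*In particular, a shortest odd cycle in an undirected graph without negative cycles can be found in deterministic time $N^{O(\log^2N(\log\log N)^4)}$.*

We derive it from an algebraic theorem.

**Theorem 1.2.** *Let $\mathbf F$ be a field of characteristic zero, and let $r\ge2$. For $s=1,\dots,q$, let $c_s\in\mathbf F$ and*
$$A^{(s)}=A^{(s)}_0+A^{(s)}_1x_1+\dots+A^{(s)}_{m_0}x_{m_0},$$
*where the $A_i^{(s)}$ are skew-symmetric matrices of even order over $\mathbf F[t]$ and $\operatorname{rank}A^{(s)}_i\le r$ for $i\ge1$. Let $N\ge4$ bound $q$, $r$, $m_0$, the orders, and the degrees of the entries. Then the degree in $t$ of*
$$f:=\sum_{s=1}^q c_s\operatorname{Pf}A^{(s)}$$
*can be computed deterministically with $N^{O(\Delta)}$ arithmetic operations, where $\Delta=O(qr^2\log^2N\log^4(qr\log N))$.*

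**Corollary 1.3.** *Let $A=\sum_iA_i(t)x_i$, where each $A_i(t)$ is a densely encoded polynomial matrix over $\mathbf Q$ of polylogarithmic rank. The maximum degrees of the minors of $A$, for all orders, can be computed in deterministic quasi-polynomial time.*

These results do not place the problems in P. The running time is quasi-polynomial, it depends on the values of the weights rather than their bit-lengths, and the proof needs characteristic zero.

Our approach bears some resemblance to Iwamasa's treatment [14] of Corollary 1.3 for generic partitioned matrices with $2\times2$ blocks. There, every node carries a small vector space, a *labeling* selects a basis of it, and the dual potential is determined by that basis. Optimality then reduces to conditions on one edge at a time.

We work in a nonlinear setting. Our nodes are the sets $T$ of polylogarithmically many variables. The space at $T$ holds the data that determine how the Pfaffians depend on these variables, and its dimension is polylogarithmic. A labeling selects a basis of this space, and hence a system of local coordinates. We prove that if certain local conditions hold, then all these coordinates have sufficiently many integral Taylor coefficients, which certifies optimality. The main step turns a violation of integrality at $T$ into a substantially smaller violation at a slightly larger set.

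**Related work.** For $\Gamma=\mathbf Z_2$, the unweighted problem on general graphs and the bounded correct parity problem on bipartite graphs are in P [6]. An $\ell$-th smallest perfect matching can be found in $n^{O(\ell)}$ time [5]. Without labels, weighted linear matroid parity is in P by Iwata and Kobayashi [15]. Chatterjee, Ghosh, Gurjar, and Raj [4] test equality of two determinants with rank-one coefficients. See Hirai [12] for polyhedral aspects of weighted Edmonds' problem.

Several tools below come from earlier work. Improving a substitution by local changes is due to Geelen [9], and Bläser, Jindal, and Pandey [2] use it to approximate rank. Jacobians are used for identity testing in [1]. Lemma 4.3 is a version over a valuation ring of the cone-closed bases of Forbes, Ghosh, and Saxena [8]. The fact that restrictions of bounded-read determinants have few parameters underlies lower bounds such as [13]. The doubling of a scale in each round is familiar from Newton's iteration and from the isolation of matchings [7, 20].

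**Organization.** Section 2 introduces stable substitutions and labelings, and states the optimality theorem. Section 3 gives the algorithm and derives the results above. Sections 4–6 prove the optimality theorem.

**Notations.** Let $[k]:=\{1,\dots,k\}$ and $\mathbf K:=\mathbf F(t)$. We write $\deg$ for the degree in $t$, with $\deg0=-\infty$. Let $\mathcal O:=\{c\in\mathbf K\mid\deg c\le0\}$. Its elements are called *integral*, and nonzero integers are units of $\mathcal O$. A vector or power series is integral if all its coefficients are.

For a polynomial $h$ over $\mathbf K$, $\deg h$ is the maximum degree of its coefficients. This degree is additive on products and invariant under shifts of the variables by elements of $\mathbf F$.

For a series $h$ in $y_1,\dots,y_m$ and $S\subseteq[m]$, we obtain $h|_S$ by setting $y_i=0$ for $i\notin S$. A vector indexed by $S$ is regarded as a vector indexed by $[m]$ that is zero outside $S$. Exponents $e\in\mathbf N^m$ are ordered componentwise, and $|e|:=\sum_ie_i$. A *lower set* is a downward closed set of exponents.

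## 2 Optimality theorem

Throughout this section we fix an instance of Theorem 1.2.

### 2.1 Local data

By adding constant diagonal blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, we may assume that all $A^{(s)}$ have the same order $n$ with $2\le n\le N$. Let $Z^{(s)}$ be a skew-symmetric matrix whose entries above the diagonal are new variables. Define
$$M^{(s)}:=A^{(s)}+t^{-nN}Z^{(s)},\qquad F:=\sum_sc_s\operatorname{Pf}M^{(s)},\qquad D:=\prod_s\operatorname{Pf}M^{(s)}.$$
Every term of $F$ that involves a new variable has negative degree, while $f$ is a polynomial in $t$. Hence
$$\deg f=\deg F\ \text{ if }\deg F\ge0,\qquad f=0\ \text{ otherwise}.\tag{2.1}$$

Rename all the variables as $x_1,\dots,x_m$, so that $m=N^{O(1)}$. The coefficient $M_i^{(s)}$ of $x_i$ in $M^{(s)}$ has rank at most $r$. A substitution $a\in\mathbf F^m$ is *regular* if $D(a)\ne0$.

We fix the parameters
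$$\Delta:=2^\ell,\qquad\rho:=2\ell+1,\qquad\tau:=\rho\,\ell\lceil\log_2n\rceil,$$
where $\ell$ is the least positive integer such that $\Delta\ge qr^2\tau^2$. Then $\ell=O(\log(qr\log N))$, the value $\Delta$ is as in Theorem 1.2, and $\rho\le\tau\le\Delta$.

A *node* is a set $T\subseteq[m]$ with $|T|\le\tau$. For a node $T$ and $s\in[q]$, choose among the columns of the $M^{(s)}_i$ $(i\in T)$ a basis of their span. Let $U^{(s)}_T$ be the matrix of these columns, of which there are at most $r\tau$. The *local data* $\pi_T(x)$ is the vector that lists, for each $s$,

- the entries above the diagonal of $G_T^{(s)}:=(U_T^{(s)})^\top(M^{(s)})^{-1}U_T^{(s)}$, and
- $\operatorname{Pf}M^{(s)}$, unless $U^{(s)}_T$ has $n$ columns.

Its length $d_T$ satisfies $1\le d_T\le\Delta$. Note that $F$ is a linear function of $\pi_\emptyset$.

Let $J_T:=D^2\,\partial\pi_T/\partial x$. This is a $d_T\times m$ polynomial matrix, because the entries of $\operatorname{Pf}(M)\,M^{-1}$ are, up to sign, sub-Pfaffians of $M$.

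**Lemma 2.1.** *Let $a$ be regular.*

1. *For every node $T$, the matrix $J_T(a)$ has rank $d_T$.*
2. *Let $T'$ be a node containing $T\cup R$. Let $u,v,v'$ be vectors of power series without constant terms, with $u$ zero outside $R$. If $\pi_{T'}(a+v)=\pi_{T'}(a+v')$, then $\pi_T(a+u+v)=\pi_T(a+u+v')$.*

*Proof.* We treat each $s$ separately and omit it from the notation.

(1) The variables of $Z$ move $M=M(a)$ in an arbitrary skew-symmetric direction $X$, and they do not affect the other matrices. Then $Y:=M^{-1}XM^{-1}$ is also an arbitrary skew-symmetric matrix. The derivatives of $G_T$ and $\operatorname{Pf}M$ in the direction $X$ are
$$-U_T^\top YU_T\qquad\text{and}\qquad\tfrac12\operatorname{Pf}(M)\operatorname{tr}(MY).$$
The first ranges over all skew-symmetric matrices, since $U_T$ has independent columns. If the second is a linear function of the first, then $M=U_TCU_T^\top$ for some $C$. This forces $U_T$ to have $n$ columns, and in that case the Pfaffian is not listed.

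(2) Put $U:=U_{T'}$ and $G:=G_{T'}$. The hypothesis says that $G$ takes the same value at $a+v$ and $a+v'$. So does $\det M$: either $\operatorname{Pf}M$ is listed, or $U$ is square and $\det M=(\det U)^2/\det G$.

Write $\sum_iu_iM_i=UCU^\top$ and $U_T=UL$, where $C$ and $L$ do not depend on $x$. Then
$$G_T(x+u)=L^\top G(x)\bigl(I+CG(x)\bigr)^{-1}L,\qquad\det M(x+u)=\det M(x)\,\det\bigl(I+CG(x)\bigr).$$
Thus $G_T$ and $\det M$ agree at $a+u+v$ and $a+u+v'$. The two Pfaffians have the same square and the same nonzero constant term, so they also agree. ∎

### 2.2 Stable substitutions

For a node $T$ and a tuple $B$ of $d_T$ indices, let $h_{T,B}$ be the determinant of the columns of $J_T$ indexed by $B$. For $b\in B$, let $B[b\to j]$ be the tuple obtained by replacing $b$ with $j$.

The *tests* are the polynomial $F$, the polynomials $\operatorname{Pf}M^{(s)}$, and all the Wronskians
$$\det\bigl(\partial^\kappa h_{T,B[b\to j]}\bigr)_{\kappa\in\mathcal E,\ j\in I}.\tag{2.2}$$
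Here $T$ is a node, $B$ is a tuple of $d_T$ distinct indices, and $b\in B$. Further, $I\subseteq[m]$, and $\mathcal E\subset\mathbf N^m$ is a lower set with $1\le|\mathcal E|=|I|\le\Delta$. Taking $\mathcal E=\{0\}$ shows that every $h_{T,B[b\to j]}$, and in particular every $h_{T,B}$, is a test.

A lower set can be grown from $\{0\}$ by repeatedly adding a unit vector to an element already present. Hence there are $(\Delta m)^{O(\Delta)}$ choices for $\mathcal E$, each involving fewer than $\Delta$ variables. The number of tests is thus $N^{O(\Delta)}$.

A regular substitution $a$ is *stable* if it satisfies the following condition.

**(Stab)** For every test $h$ and every $S\subseteq[m]$ with $|S|\le3\Delta$, we have $\deg\bigl(h(a+y)|_S\bigr)=\deg h(a)$.

**Theorem 2.2 (Optimality theorem).** *If $a$ is stable, then $\deg F(a)=\deg F$.*

The proof is given in Sections 4–6.

### 2.3 Labeling concept

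Let $a$ be stable. A *labeling* assigns to each node $T$ a tuple $B_T$ that maximizes $\deg h_{T,B_T}(a)$. By Lemma 2.1 (1), $h_{T,B_T}(a)\neq0$. We also regard $B_T$ as a set.

By the formal inverse function theorem, there is a unique vector $z^T(y)\in\mathbf K[[y]]^{B_T}$ without constant term such that
$$\pi_T\bigl(a+z^T(y)\bigr)=\pi_T(a+y).\tag{2.3}$$
Thus $z^T$ reproduces the effect of an arbitrary change $y$ on the local data by changing only the variables in $B_T$. It has the form
$$z^T(y)=\psi_T\bigl(\pi_T(a+y)-\pi_T(a)\bigr)\tag{2.4}$$
for a vector $\psi_T$ of power series, and $z^T|_{B_T}=(y_b)_{b\in B_T}$.

An exponent $e$ is a *violation at $T$* if the coefficient of $y^e$ in $z^T$ is not integral.

## 3 Augmentation

### 3.1 Finding a stable substitution

Initially, we set the original variables to $0$ and each $Z^{(s)}$ to a direct sum of blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The lowest term of $\operatorname{Pf}M^{(s)}$ is then $t^{-n^2N/2}$, so this substitution is regular.

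Each test is a polynomial in $x$, $t$, and $t^{-1}$. Let $\delta=N^{O(1)}$ bound its total degree in $x$ and the absolute values of its exponents of $t$. Let $H$ be the number of tests. We repeat the following.

1. Search for a test and a set $S$ that violate (Stab). If there is none, output $a$ and stop.
2. For each test $h$ with $h(a+y)|_S\ne0$, take its leading coefficient in $t$. This is a nonzero polynomial over $\mathbf F$ in the variables $x_i=a_i+y_i$ $(i\in S)$.
3. Replace the $a_i$ $(i\in S)$, one at a time, with values in $\{0,1,\dots,\delta H\}$ such that all these polynomials remain nonzero.

**Theorem 3.1.** *The algorithm outputs a stable substitution after $N^{O(\Delta)}$ arithmetic operations.*

*Proof.* In Step 3, each polynomial excludes at most $\delta$ values of the current variable, so a valid value exists. The new substitution $a'$ satisfies
$$\deg h(a')=\deg\bigl(h(a+y)|_S\bigr)\ge\deg h(a)$$
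for every test $h$, with strict inequality for at least one. In particular $a'$ is regular, since the $\operatorname{Pf}M^{(s)}$ are tests. The degree of a test takes at most $2\delta+2$ values. Hence there are at most $(2\delta+1)H$ augmentations.

To compute $h(a+y)|_S$, we retain as variables only $t$, those in $S$, and those differentiated in (2.2). All the others are set to their values in $a$. We then handle polynomials of degree $N^{O(1)}$ in $O(\Delta)$ variables, and their Pfaffians and determinants are obtained by evaluation and interpolation in $N^{O(\Delta)}$ operations. There are $N^{O(\Delta)}$ pairs $(h,S)$, so the bound follows. ∎

All coordinates of $a$ are integers with $O(\Delta\log N)$ bits, and every polynomial is recomputed from the input and $a$. Suppose that $\mathbf F$ is $\mathbf Q$ or a cyclotomic field of degree at most $N$. Then the bit complexity is $N^{O(\Delta)}$ times a polynomial in the input length.

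### 3.2 Proofs of the main results

*Proof of Theorem 1.2.* Find a stable $a$ by Theorem 3.1, compute $\deg F(a)$, and apply Theorem 2.2 and (2.1). ∎

*Proof of Theorem 1.1.* (1) We are given pairs of vectors $b_e,b_e'\in\mathbf Q^n$ $(e\in E)$ with $n$ even. A parity base is a set $P$ of $n/2$ pairs whose vectors form a basis. All parity bases have the same size. After replacing $w_e$ with $N-w_e$, we may therefore maximize nonnegative weights.

For a character $\chi$ of $\Gamma$, let
$$A^{(\chi)}:=\sum_{e\in E}x_e\,t^{w_e}\chi(\gamma_e)\bigl(b_eb_e'^\top-b_e'b_e^\top\bigr).$$
The Pfaffian expansion for matroid parity [3, 16] and the orthogonality of characters give
$$\frac1{|\Gamma|}\sum_\chi\chi(-g)\operatorname{Pf}A^{(\chi)}=\sum_{P:\ |P|=n/2,\ \gamma(P)=g}\det(b_e,b'_e)_{e\in P}\ t^{w(P)}\prod_{e\in P}x_e.$$
The degree of this polynomial is the optimal value, or $-\infty$ if there is no solution. Apply Theorem 1.2 with $q=|\Gamma|$ and $r=2$ over the $|\Gamma|$-th cyclotomic field. To obtain a solution, delete pairs one by one as long as the optimal value is unchanged.

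(2) For an edge $e=uv$, let $b_e$ and $b_e'$ be the unit vectors of $u$ and $v$, and apply (1).

(3) Represent each edge $e=uv$ by two new vertices $e_u,e_v$, joined by an edge with weight $w_e$ and label $\gamma_e$. For each original vertex $v$, take all the vertices $e_v$. Add one extra vertex if the number of edges at $v$ is odd and $v\notin T$, or if it is even and $v\in T$. Make these vertices into a clique with zero weights and labels. A set of original edges extends to a perfect matching exactly when it is a $T$-join, so (2) applies.

For the last assertion, take $T=\emptyset$, $\Gamma=\mathbf Z_2$, and $g=\gamma_e=1$. An optimal solution splits into edge-disjoint cycles, at least one of which is odd. The other cycles have nonnegative weight, so that one is a shortest odd cycle. ∎

*Proof of Corollary 1.3.* Let $A$ be of size $\mu\times\nu$. Let $X$ and $Y$ be matrices of new variables, of sizes $\mu\times(\mu-k)$ and $(\nu-k)\times\nu$. Put $A':=\left(\begin{smallmatrix}A&X\\Y&O\end{smallmatrix}\right)$. In the Laplace expansion of $\det A'$, distinct minors of $A$ of order $k$ are multiplied by polynomials with disjoint sets of monomials. Thus $\deg\det A'$ is the maximum degree of these minors. Now apply Theorem 1.2 to $\operatorname{Pf}\left(\begin{smallmatrix}O&A'\\-A'^\top&O\end{smallmatrix}\right)=\pm\det A'$. ∎

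## 4 Preliminaries for the optimality theorem

From now on, we fix a stable substitution $a$ and a labeling $(B_T)_T$.

### 4.1 Size of a violation

The *size* of an exponent $e$ is
$$\sigma(e):=\sum_ie_i^{1/\ell}.$$
It is additive on exponents with disjoint supports, and $\sigma(e')<\sigma(e)$ whenever $e'\le e$ and $e'\ne e$. Also $|\operatorname{supp}e|\le\sigma(e)\le|e|$, and only finitely many exponents have size below a given bound.

**Lemma 4.1.**

1. *$\sigma(e+e')\ge2^{1/\ell}\min\{\sigma(e),\sigma(e')\}$.*
2. *If $\kappa$ belongs to a lower set with at most $\Delta$ elements, then $\sigma(\kappa)<\rho$.*

*Proof.* (1) By concavity, $(e_i+e'_i)^{1/\ell}\ge2^{1/\ell}\bigl(e_i^{1/\ell}+e_i'^{1/\ell}\bigr)/2$. Sum over $i$.

(2) We have $\prod_i(\kappa_i+1)\le\Delta=2^\ell$. So $\kappa$ has at most $\ell$ nonzero entries, and each satisfies $\kappa_i^{1/\ell}\le2$. Hence $\sigma(\kappa)\le2\ell<\rho$. ∎

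Let $\omega(T)$ be the minimum size of a violation at $T$, or $+\infty$ if there is none. Since $z^T$ has no constant term, $\omega(T)\ge1$.

### 4.2 Consequences of stability

**Lemma 4.2.** *Let $|S|\le3\Delta$, and let $h$ be a test with $h(a+y)|_S\ne0$. Then $h(a)\ne0$, and $h(a+y)|_S/h(a)$ is a unit of $\mathcal O[[y]]$. Consequently, $h'/h(a+y)|_S$ is an integral power series for every polynomial $h'$ with $\deg h'\le\deg h(a)$.*

*Proof.* By (Stab), $h(a)\neq0$, and the polynomial $h(a+y)|_S/h(a)$ is integral with constant term $1$. ∎

**Lemma 4.3.** *Let $T$ be a node, $B:=B_T$, and $b\in B$. Let $R\subseteq S\subseteq[m]$ and $I\subseteq[m]$, with $|S|\le3\Delta$ and $|I|\le\Delta$. Put*
$$\mathbf g:=\bigl(h_{T,B[b\to j]}(a+y)|_S\bigr)_{j\in I}.$$
*There is a lower set $\mathcal E\subset\mathbf N^R$ with $|\mathcal E|\le\Delta$ such that, for every $\lambda\in\mathbf N^R$,*
$$\partial^\lambda\mathbf g=\sum_{\kappa\in\mathcal E}\beta_\kappa\,\partial^\kappa\mathbf g\tag{4.1}$$
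*for some integral power series $\beta_\kappa$ in the variables $y_i$ $(i\in S)$.*

*Proof.* If $\mathbf g=0$, take $\mathcal E=\emptyset$. Otherwise, extend $\deg$ to the field $\mathbf L:=\mathbf K(y_i\mid i\in S)$, and let $\mathcal O_{\mathbf L}$ consist of its elements of degree at most $0$. This is a discrete valuation ring whose maximal ideal is generated by $t^{-1}$. By the quotient rule, it is closed under each $\partial_i$.

Let $\mathcal M\subset\mathbf L^I$ be the $\mathcal O_{\mathbf L}$-module generated by the vectors $\partial^\kappa\mathbf g$ $(\kappa\in\mathbf N^R)$. Only finitely many of them are nonzero, so $\mathcal M$ is free of some rank $k\le\Delta$. For $i\in R$, the operator $\partial_i$ preserves both $\mathcal M$ and $t^{-1}\mathcal M$.

Order $\mathbf N^R$ by the graded lexicographic order. Let $\mathcal E$ consist of those $\kappa$ for which the class of $\partial^\kappa\mathbf g$ in $\mathcal M/t^{-1}\mathcal M$ is not spanned by the classes for earlier exponents. If $\kappa\notin\mathcal E$, applying $\partial_i$ to the corresponding relation shows that $\kappa+\mathbf 1_i\notin\mathcal E$, where $\mathbf 1_i$ is the $i$-th unit vector. Hence $\mathcal E$ is a lower set.

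By Nakayama's lemma, the vectors $\partial^\kappa\mathbf g$ $(\kappa\in\mathcal E)$ form a basis of $\mathcal M$. Thus $|\mathcal E|=k$, and (4.1) holds with $\beta_\kappa\in\mathcal O_{\mathbf L}$.

Choose $k$ coordinates in $I$ on which this basis has a nonzero determinant $W$. Then $W=h(a+y)|_S$ for a test $h$ of the form (2.2). By Cramer's rule, $\beta_\kappa=W_\kappa/W$ for a polynomial $W_\kappa$. Since $\beta_\kappa\in\mathcal O_{\mathbf L}$, we have $\deg W_\kappa\le\deg W=\deg h(a)$. By Lemma 4.2, $\beta_\kappa$ is an integral power series. ∎

### 4.3 Outline

We prove the following two propositions in Sections 5 and 6, respectively.

**Proposition 4.4.** *If $T$ is a node, $S\supseteq B_T$, and $|S|\le3\Delta$, then $z^T|_S$ is integral.*

**Proposition 4.5.** *If $|T|\le\tau-\rho$ and $\omega(T)<+\infty$, then there is a node $T'$ with $|T'|\le|T|+\rho$ and $\omega(T')\le2^{-1/\ell}\omega(T)$.*

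*Proof of Theorem 2.2.* If $\omega(\emptyset)$ is finite, we can apply Proposition 4.5 successively $\ell\lceil\log_2n\rceil$ times, starting from $\emptyset$. This gives a node $T$ with $1\le\omega(T)\le\omega(\emptyset)/n$. Hence $\omega(\emptyset)\ge n$ in every case. It follows that the coefficient of $y^e$ in $z^\emptyset$ is integral whenever $|e|\le n/2$.

Since $F$ is a linear function of $\pi_\emptyset$, equation (2.3) gives
$$F(a+y)=F\bigl(a+z^\emptyset(y)\bigr).$$
By (Stab), every coefficient of $F(a+y)|_{B_\emptyset}$ has degree at most $\deg F(a)$. So the same holds for the coefficients of $y^e$ with $|e|\le n/2$ on the right-hand side. The left-hand side is a polynomial of total degree at most $n/2$ in $y$. Therefore $\deg F\le\deg F(a)$, and the reverse inequality is clear. ∎

## 5 Base case: exponents with small support

*Proof of Proposition 4.4.* Write $B:=B_T$ and $z:=z^T$. By Cramer's rule,
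$$\partial_j\pi_T=\sum_{b\in B}\varphi_{jb}\,\partial_b\pi_T\quad\text{at }a+y,\qquad\text{where}\quad\varphi_{jb}(y):=\frac{h_{T,B[b\to j]}(a+y)}{h_{T,B}(a+y)}.$$
By (2.4) and the chain rule,
$$\partial_jz=\sum_{b\in B}\varphi_{jb}\,\partial_bz\qquad(j\in[m]).\tag{5.1}$$
By (Stab) and the choice of $B$, we have
$$\deg\bigl(h_{T,B[b\to j]}(a+y)|_S\bigr)=\deg h_{T,B[b\to j]}(a)\le\deg h_{T,B}(a).$$
Lemma 4.2 then shows that $\varphi_{jb}|_S$ is integral.

We show that the coefficient $z_e$ of $y^e$ is integral for every $e$ supported on $S$. The proof is by induction on $k:=\sum_{j\in S\setminus B}e_j$. The case $k=0$ follows from $z|_B=(y_b)_{b\in B}$.

If $k>0$, choose $j\in S\setminus B$ with $e_j>0$, and compare the coefficients of $y^{e-\mathbf 1_j}$ in (5.1). The left-hand side gives $e_jz_e$. The right-hand side gives an integral combination of coefficients of $z|_S$ whose degree in the variables of $S\setminus B$ is less than $k$. Since $e_j$ is a unit of $\mathcal O$, the coefficient $z_e$ is integral. ∎

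## 6 General case: shrinking a violation

*Proof of Proposition 4.5.* Write $B:=B_T$ and $z:=z^T$. Let $e$ be a violation at $T$ of minimum size $s:=\omega(T)$. By Proposition 4.4, $|\operatorname{supp}e|>\rho$. Choose $R\subseteq\operatorname{supp}e$ with $|R|=\rho$, and put
$$T':=T\cup R,\qquad B':=B_{T'},\qquad S:=R\cup B\cup B'.$$
Then $T'$ is a node and $|S|\le3\Delta$. Suppose, for a contradiction, that $s':=\omega(T')>2^{-1/\ell}s$.

Split $y=u+v$, where $u$ consists of the variables in $R$ and $v$ of the others. Accordingly, write $y^e=u^\lambda v^{\bar e}$. Then
$$s=\sigma(\lambda)+\sigma(\bar e),\qquad\sigma(\lambda)\ge\rho.\tag{6.1}$$

**Step 1: passing to the labeling of $T'$.** By (2.3), $\pi_{T'}(a+v)=\pi_{T'}(a+z^{T'}(v))$. Lemma 2.1 (2) and (2.4) then give
$$z(u+v)=z\bigl(u+z^{T'}(v)\bigr).\tag{6.2}$$
Write $z^{T'}(v)=p(v)+\eta(v)$, where $p$ collects the terms whose exponents have size less than $s'$. The vector $p$ is integral. Both $p$ and $\eta$ are indexed by $B'$ and have no constant term.

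Let $\mathcal I$ be the ideal of power series in which every monomial $u^\kappa v^{e'}$ satisfies $\sigma(e')>s$. We write $\equiv$ for congruence modulo $\mathcal I$. Since $2^{1/\ell}s'>s$, Lemma 4.1 (1) gives $\eta_i\eta_j\in\mathcal I$ for all $i,j\in B'$. The Taylor expansion of (6.2) around $u+p$ is therefore
$$z(y)-z(u+p)\equiv\sum_{j\in B'}(\partial_jz)(u+p)\,\eta_j.\tag{6.3}$$

**Step 2: normalization.** Let $Q$ be the square matrix with columns $\partial_bz$ $(b\in B)$, and define
$$\xi:=\frac{h_{T,B}(a+u+p)}{h_{T,B}(a)}\,Q(u+p)^{-1}\bigl(z(y)-z(u+p)\bigr).$$
The vector $u+p$ is integral and zero outside $S$. By Proposition 4.4, both $z(u+p)$ and $Q(u+p)$ are integral. Moreover $Q(0)$ is the identity matrix, so $Q(u+p)^{-1}$ is integral. By Lemma 4.2, the scalar factor is integral with constant term $1$.

Thus $\xi$ is obtained from $z(y)$ by subtracting an integral vector and multiplying by an integral matrix whose constant term is the identity. The minimality of $\sigma(e)$ now implies the following.

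- **(a)** Every coefficient of $\xi$ at an exponent of size less than $s$ is integral.
- **(b)** For some $b\in B$, the coefficient of $u^\lambda v^{\bar e}$ in $\xi_b$ is not integral.

Fix such a $b$, and let $\mathbf g$ be the vector in Lemma 4.3 with $I:=B'$. Substituting (5.1) into (6.3), we obtain
$$\xi_b\equiv\frac1{h_{T,B}(a)}\sum_{j\in B'}\mathbf g_j(u+p)\,\eta_j.\tag{6.4}$$

**Step 3: lowering the exponent on $R$.** For $\kappa\in\mathbf N^R$, let $\xi_{b,\kappa}(v)$ be the coefficient of $u^\kappa$ in $\xi_b$. Since $p$ and $\eta$ do not involve $u$, congruence (6.4) gives
$$\kappa!\,\xi_{b,\kappa}\equiv\frac1{h_{T,B}(a)}\sum_{j\in B'}(\partial^\kappa\mathbf g_j)(p)\,\eta_j.$$
Evaluating (4.1) at $p$, we obtain
$$\lambda!\,\xi_{b,\lambda}\equiv\sum_{\kappa\in\mathcal E}\beta_\kappa(p)\,\kappa!\,\xi_{b,\kappa},$$
where each $\beta_\kappa(p)$ is an integral series in $v$.

Compare the coefficients of $v^{\bar e}$. The ideal $\mathcal I$ does not contribute, because $\sigma(\bar e)\le s$. The right-hand side gives an integral combination of the coefficients of $u^\kappa v^{e'}$ in $\xi_b$, with $\kappa\in\mathcal E$ and $e'\le\bar e$. By Lemma 4.1 (2) and (6.1), each such exponent has size
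$$\sigma(\kappa)+\sigma(e')<\rho+\sigma(\bar e)\le s.$$
By (a), all these coefficients are integral. Since $\lambda!$ is a unit of $\mathcal O$, the coefficient of $u^\lambda v^{\bar e}$ in $\xi_b$ is integral as well. This contradicts (b). ∎
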